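\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Que}{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Cact}{\mathrm{Cact}}

\begin{document}
\title{The cactus group embeds in the completed braid group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Etingof, Henriques, Kamnitzer and Rains constructed a homomorphism from the cactus group to the prounipotent completion of the braid group. We prove that it is injective for any number of strands, and that so are its analogues in types $B$, $I_2$, $\widetilde A$ and $\widetilde C$. In particular the corresponding pure cactus groups are residually torsion-free nilpotent. The proof shows that a normal cube path of length $k$ is sent to an automorphism of a free $\Q$-group which requires exactly $k$ rounds of root extraction.

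\medskip\noindent{\sc R\'esum\'e.} Le groupe de cactus se plonge dans le compl\'et\'e pro-unipotent du groupe de tresses. La longueur d'un chemin cubique normal se lit dans l'action sur un $\Q$-groupe libre.
\end{abstract}
\maketitle

\section*{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite, let $A$ be its Artin-Tits group, and let $P$ be the kernel of the projection $A\to W$. A subset $I$ of $S$ is \emph{spherical} if the subgroup $W_I$ that it generates is finite. We then write $w_I$ for the longest element of $W_I$ and $\Delta_I\in A$ for its reduced positive lift. Let $\I$ be the set of non-empty spherical subsets that are connected in the Coxeter graph. We call $I$ and $J$ \emph{orthogonal}, and write $I\perp J$, if they are disjoint and no edge joins them.

\begin{Def}[\cite{DJS,HK}]
The \emph{cactus group} $\Cact_W$ has generators $\gamma_I$, $I\in\I$, and relations
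$$\gamma_I^2=1,\qquad \gamma_I\gamma_J=\gamma_J\gamma_I\ \text{ if } I\perp J,\qquad \gamma_J\gamma_I\gamma_J=\gamma_{w_JIw_J}\ \text{ if } I\subset J .$$
The \emph{pure cactus group} is the kernel of the map $\Cact_W\to W$, $\gamma_I\mapsto w_I$.
\end{Def}

When $W$ is the symmetric group $\mathfrak S_n$, the group $A$ is the braid group $\mathcal B_n$. The pure cactus group is then the fundamental group of the real locus $\overline M_{0,n+1}(\mathbb R)$ of the moduli space of stable rational curves.

The elements $\Delta_I$ satisfy the last two families of relations (with conjugation by $\Delta_J$ in the third), but they are not involutions. This can be corrected in a completion. A \emph{$\Q$-group} is a group in which every element has a unique $m$-th root for every $m\geq1$. The Malcev completion $\widehat P$ of $P$ is a $\Q$-group, and replacing $P$ by $\widehat P$ in $A$ gives an extension $\widehat A$ of $W$ by $\widehat P$. The formula
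$$\xi(\gamma_I)=(\Delta_I^2)^{-1/2}\,\Delta_I$$
defines a homomorphism $\xi:\Cact_W\to\widehat A$. It is the universal form of Drinfeld's unitarization of the $R$-matrix \cite{Dri}. It was introduced by Etingof, Henriques, Kamnitzer and Rains \cite[Section 3]{EHKR} for symmetric groups, and by Rouquier and White \cite{RW} for other Coxeter groups. The problem of its injectivity goes back to \cite{EHKR} and, as far as we know, has remained open. Our first result solves it in the setting of that paper and for four further families.

\begin{Thm}\label{main}
For every $n$, the homomorphism $\xi:\Cact_{\mathfrak S_n}\to\widehat{\mathcal B}_n$ is injective. The homomorphism $\xi$ is also injective when $W$ has type $B_n$, $\widetilde A_n$ or $\widetilde C_n$ with $n\geq2$, or type $I_2(m)$ with $3\leq m<\infty$.
\end{Thm}

\begin{Cor}\label{cor}
{\rm(i)} For these types, the pure cactus group is residually torsion-free nilpotent, hence bi-orderable. In particular this holds for $\pi_1(\overline M_{0,n+1}(\mathbb R))$.

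{\rm(ii)} If $g\neq1$ lies in the pure cactus group of $\mathfrak S_n$, then for some $N$ the element $\xi(g)$ acts non-trivially on a tensor product of $n$ finite rank $U_\hbar(\mathfrak{gl}_N)$-modules.
\end{Cor}

The closest earlier result is due to Mostovoy \cite{Mos}. By embedding the pure cactus group of $\mathfrak S_n$ in a right-angled Coxeter group, he showed that it is residually nilpotent and that a subgroup of finite index is residually torsion-free nilpotent. See also \cite{Gen,Yu}. These arguments do not involve $\xi$. Dos Santos and Parkinson \cite{DP} show that the map from $\Cact_W$ to Lusztig's asymptotic algebra derived from $\xi$ is in general not injective, and they record the case of the Hecke algebra as unknown. We do not decide that case. Our statements concern the discrete cactus group; for its own completion see \cite{EHKR,KW}.

Our method comes from Godelle \cite{God}. He considers the LCM-homomorphisms of Crisp \cite{Cri}, extended to allow infinite labels, which send generators to elements $\Delta_I$. He proves that in type FC they send the normal cube paths of Niblo and Reeves \cite{NR} to normal cube paths. This is a condition on two consecutive cubes, and injectivity follows from it. Elements of $\Cact_W$ are also represented by normal cube paths (Definition \ref{normal}), but we need something to replace the cube complex on the side of $\widehat{\mathcal B}_n$.

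Let $F$ be the free group on $x_1,\dots,x_{n+1}$ and let $F^\Q$ be the free $\Q$-group on the same letters. Put $G_0=F$, and let $G_{k+1}$ be the subgroup of $F^\Q$ generated by the rational powers of the elements of $G_k$. Thanks to a theorem of Jaikin-Zapirain \cite{JZ}, Artin's action of $\mathcal B_n$ on $F$ gives an action of the image of $\xi$ on $F^\Q$. Our second result says that each cube raises the level by exactly one.

\begin{Thm}\label{depth}
If $g\in\Cact_{\mathfrak S_n}$ is represented by a normal cube path of length $k\geq1$, then $\xi(g)(F)$ is contained in $G_k$ and is not contained in $G_{k-1}$.
\end{Thm}

Section 1 collects the facts we need on completions, trees and free $\Q$-groups. In Section 2 we construct normal cube paths in cactus groups and show that foldings preserve them. Section 3 contains the proofs of the results above.

\section{Generalities}

\subsection{Completions}
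A nilpotent group $N$ has a rationalization $N\otimes\Q$. This is a nilpotent $\Q$-group through which every homomorphism from $N$ to a nilpotent $\Q$-group factors uniquely. The kernel of $N\to N\otimes\Q$ is the torsion subgroup. The Malcev completion of a group $G$ with lower central series $(\Gamma_cG)$ is the $\Q$-group
$$\widehat G=\varprojlim_c\ (G/\Gamma_cG)\otimes\Q .$$
We define $\widehat A$ as the quotient of $\widehat P\rtimes A$ in which each element of $P$ is identified with its image in $\widehat P$. A homomorphism $\varphi:A\to A'$ between Artin-Tits groups with $\varphi(P)\subset P'$ induces a homomorphism $\widehat\varphi:\widehat A\to\widehat{A'}$.

By uniqueness of roots, $ax^ra^{-1}=(axa^{-1})^r$ for $a\in\widehat A$, $x\in\widehat P$ and $r\in\Q$. In particular, an element that commutes with $x$ commutes with $x^r$. For $I\subset J$ in $\I$, we have $\Delta_J\Delta_I\Delta_J^{-1}=\Delta_{w_JIw_J}$, and $\Delta_J^2$ commutes with $\Delta_I$ \cite{BS}. It follows that the elements $\xi(\gamma_I)$ satisfy the relations of $\Cact_W$.

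\subsection{Trees}
We use Bass-Serre theory as in \cite{Ser}. All actions on trees are without inversion. An element either fixes a vertex, and then its fixed set is a subtree, or is \emph{hyperbolic}. A hyperbolic element has unbounded orbits and an axis, which it shares with its non-trivial powers.

\begin{Def}
A family $(c_a)$ of elements of infinite order in a group $G$ is \emph{malnormal in $G$} if, for $g\in G$, the condition $g\langle c_a\rangle g^{-1}\cap\langle c_b\rangle\neq1$ implies $a=b$ and $g\in\langle c_a\rangle$.
\end{Def}

For such a family, $\langle c_a\rangle$ is the centralizer of $c_a$, and these subgroups are pairwise non-conjugate. In a free group, non-trivial elements that are not proper powers and generate pairwise non-conjugate subgroups form a malnormal family.

\subsection{Free $\Q$-groups}
Every map from $\{x_1,\dots,x_{n+1}\}$ to a $\Q$-group extends uniquely to a homomorphism defined on $F^\Q$. For $c\in F^\Q$ we write $c^\Q=\{c^r\mid r\in\Q\}$.

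\begin{Thm}[Baumslag \cite{Bau}; see also \cite{MR}]\label{tower}
The group $F$ embeds in $F^\Q$, and $F^\Q=\bigcup_kG_k$. In $G_k$, the centralizer of each non-trivial element is a malnormal subgroup isomorphic to $\Z$ or to $\Q$. Let $\langle c\rangle$ run through representatives of the conjugacy classes of cyclic centralizers of $G_k$. Then $G_{k+1}$ is the tree product of $G_k$ and the groups $c^\Q\cong\Q$, each amalgamated with $G_k$ along $\langle c\rangle$.
\end{Thm}

Let $T_k$ be the Bass-Serre tree of this decomposition of $G_{k+1}$, and let $v_k$ be its vertex with stabilizer $G_k$. If $(c_a)$ is malnormal in $G_k$, the subgroups $\langle c_a\rangle$ can be taken among the representatives. This gives the following statement.

\begin{Cor}\label{edges}
Let $(c_a)$ be malnormal in $G_k$. For each $a$, the tree $T_k$ has an edge with stabilizer $\langle c_a\rangle$ joining $v_k$ to a vertex with stabilizer $c_a^\Q$. These edges lie in pairwise distinct $G_{k+1}$-orbits.
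\end{Cor}

\begin{Thm}[Jaikin-Zapirain \cite{JZ}]\label{jz}
Free $\Q$-groups are residually torsion-free nilpotent.
\end{Thm}

We use this in the following well-known form.

\begin{Cor}\label{magnus}
The natural homomorphism $F^\Q\to\widehat F$ is injective.
\end{Cor}

\begin{proof}
Let $x\neq1$ in $F^\Q$. By Theorem \ref{jz}, there is a homomorphism $f$ from $F^\Q$ to a nilpotent $\Q$-group with $f(x)\neq1$. Its restriction to $F$ factors through some $(F/\Gamma_cF)\otimes\Q$. Since $f$ is determined by this restriction, $f$ factors through $\widehat F$.
\end{proof}

\section{Normal cube paths}

\subsection{Cubes in cactus groups}
Two elements $I,J$ of $\I$ are \emph{compatible} if $I\subset J$, $J\subset I$ or $I\perp J$. Otherwise they \emph{cross}: neither contains the other and $I\cup J$ is connected. For $I$ compatible with $J$, put $J\cdot I=w_JIw_J$ if $I\subset J$, and $J\cdot I=I$ otherwise. The map $I\mapsto J\cdot I$ is an involution of the set of elements compatible with $J$. It preserves cardinality, inclusion and orthogonality.

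A \emph{nested set} is a set $C$ of pairwise compatible elements of $\I$. List its members $I_1,\dots,I_r$ so that $I_a\subset I_b$ implies $a\leq b$, and put
$$\gamma_C=\gamma_{I_1}\cdots\gamma_{I_r},\qquad \Delta_C=\Delta_{I_1}\cdots\Delta_{I_r},\qquad w_C=w_{I_1}\cdots w_{I_r}.$$
Incomparable members are orthogonal, so these products do not depend on the listing. Since $\Delta_{I_b}^2$ commutes with $\Delta_{I_a}$ for $a\leq b$, we have
\begin{equation}\label{xiC}
\xi(\gamma_C)=\Big(\prod_{I\in C}(\Delta_I^2)^{-1/2}\Big)\,\Delta_C ,
\end{equation}
and the factors in the parentheses commute.

\begin{Lem}\label{cube}
Let $C$ be a nested set.

{\rm(i)} If $J\in C$, then $\gamma_C=\gamma_J\,\gamma_{J\cdot(C\setminus\{J\})}$.

{\rm(ii)} For each $I\in C$ there is $I^*\in\I$ with $w_C^{-1}W_Iw_C=W_{I^*}$ and $|I^*|=|I|$. The set $C^*=\{I^*\mid I\in C\}$ is nested, and $\gamma_C^{-1}=\gamma_{C^*}$.
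\end{Lem}

\begin{proof}
(i) A member $I$ listed before $J$ is contained in $J$ or orthogonal to $J$, so $\gamma_I\gamma_J=\gamma_J\gamma_{J\cdot I}$. A member listed after $J$ satisfies $J\cdot I=I$. It suffices to move $\gamma_J$ to the left.

(ii) We use induction on $|C|$, the empty set being trivial. Let $J$ be maximal in $C$ and let $D=C\setminus\{J\}$, so that $\gamma_C=\gamma_D\gamma_J$. Each member of $D$ is properly contained in $J$ or orthogonal to $J$, so $w_D$ normalizes $W_J$. Inclusion and orthogonality can be read on the subgroups $W_I$. Hence each member of $D^*$ is also properly contained in $J$ or orthogonal to $J$. Conjugating by $w_J$, we find that the sets $I^*$ exist and that $C^*=\{J\}\cup J\cdot D^*$. This set is nested, and (i) gives $\gamma_{C^*}=\gamma_J\gamma_{D^*}=\gamma_C^{-1}$.
\end{proof}

\begin{Def}\label{normal}
A \emph{normal cube path} of length $k$ is a sequence $(C_1,\dots,C_k)$ of non-empty nested sets such that, for $1\leq j<k$, every member of $C_{j+1}$ crosses some member of $C_j^*$. It \emph{represents} the element $\gamma_{C_1}\cdots\gamma_{C_k}$.
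\end{Def}

In the cube complex of \cite{DJS}, the edges $\gamma_I$, $I\in C$, span a cube from $1$ to $\gamma_C$, and $C^*$ labels the edges of that cube at $\gamma_C$. So this is the condition of \cite{NR}. We only need the existence of such paths, which we check directly.

\begin{Prop}\label{exist}
Every $g\neq1$ in $\Cact_W$ is represented by a normal cube path of positive length.
\end{Prop}

\begin{proof}
Write $g=\gamma_{C_1}\cdots\gamma_{C_k}$, with nested sets that may be empty, so that $\sum_j j\,|C_j|$ is minimal. Suppose that some $J\in C_{j+1}$ is compatible with all members of $C_j^*$. By Lemma \ref{cube}(i), $\gamma_{C_{j+1}}=\gamma_J\gamma_D$ with $|D|=|C_{j+1}|-1$. By the same statement, $\gamma_J\gamma_{C_j^*}=\gamma_E$, where $E=J\cdot(C_j^*\setminus\{J\})$ if $J\in C_j^*$, and $E=\{J\}\cup J\cdot C_j^*$ otherwise. Taking inverses gives $\gamma_{C_j}\gamma_J=\gamma_{E^*}$, with $|E^*|\leq|C_j|+1$. Replacing $(C_j,C_{j+1})$ by $(E^*,D)$ lowers the sum, which is impossible.

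So every member of $C_{j+1}$ crosses a member of $C_j^*$. In particular empty sets occur only at the end, and we delete them.
\end{proof}

We say that $W$ has \emph{property} {\bf(N)} if $\xi(\gamma_{C_1}\cdots\gamma_{C_k})\neq1$ for every normal cube path of positive length. By Proposition \ref{exist}, this property implies that $\xi$ is injective.

\subsection{Foldings}
Let $(W,S)$ and $(W',S')$ be Coxeter systems whose labels $m_{s,t}$ are finite. Let $p(s)$, $s\in S$, be pairwise disjoint non-empty spherical subsets of $S'$. Suppose that, for $s\neq t$, both alternating products of $m_{s,t}$ factors in $\Delta_{p(s)}$ and $\Delta_{p(t)}$ are equal to the least common multiple of these two elements. Then $s\mapsto\Delta_{p(s)}$ defines an \emph{LCM-homomorphism} $\varphi_p:A\to A'$ \cite{Cri}. It maps $P$ into $P'$, and it preserves least common multiples \cite[Th\'eor\`eme 2.10]{God}. Hence, for spherical $I$, the set $p(I)=\bigcup_{s\in I}p(s)$ is spherical and $\varphi_p(\Delta_I)=\Delta_{p(I)}$.

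\begin{Def}
We call $\varphi_p$ a \emph{folding} if the following hold in the Coxeter graphs.

{\bf(F1)} If $s=t$, or if $s$ and $t$ are not joined, then no edge joins $p(s)$ to $p(t)$.

{\bf(F2)} If $s$ and $t$ are joined, then every element of $p(s)$ is joined to an element of $p(t)$.
\end{Def}

We shall use four classical foldings. The vertices of $A_r$ are numbered $1,\dots,r$, and those of $\widetilde A_r$ are numbered modulo $r+1$.
\begin{itemize}
\item $B_n\to A_{2n-1}$, with the sets $\{i,2n-i\}$, $1\leq i\leq n$.
\item $I_2(m)\to A_{m-1}$, with the set of odd vertices and the set of even vertices.
\item $\widetilde C_n\to\widetilde A_{2n-1}$, with the sets $\{i,-i\}$, $0\leq i\leq n$.
\item $\widetilde A_{n-1}\to\widetilde A_{2n-1}$ for $n\geq3$, with the sets $\{i,i+n\}$.
\end{itemize}
In each case, when $s$ and $t$ are joined, $p(s)$ and $p(t)$ form a bipartition of a disjoint union of graphs of type $A_{m_{s,t}-1}$. These graphs have Coxeter number $m_{s,t}$, which gives the condition on least common multiples \cite{BS,Cri}.

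Maps between cactus groups obtained by folding appear in \cite{Tor}. The next statement is the analogue for cactus groups of \cite[Proposition 3.7]{God}.

\begin{Prop}\label{fold}
Let $\varphi_p$ be a folding. For a nested set $C$, let $p(C)$ be the set of connected components of the sets $p(I)$, $I\in C$. Then $p(C)$ is nested and $\widehat\varphi_p(\xi(\gamma_C))=\xi(\gamma_{p(C)})$. Moreover $p$ sends normal cube paths to normal cube paths. In particular, if $W'$ has property {\bf(N)}, then so does $W$.
\end{Prop}

\begin{proof}
By {\bf(F2)}, each component of $p(I)$ meets $p(s)$ for every $s\in I$. So a component of $p(I)$ can lie in a component of $p(J)$ only if $I\subset J$. If $I\subset J$, each component of $p(I)$ lies in one component of $p(J)$ and is orthogonal to the others. If $I\perp J$, then $p(I)\perp p(J)$ by {\bf(F1)}. Thus $p(C)$ is nested and $\varphi_p(\Delta_C)=\Delta_{p(C)}$. The formula for $\widehat\varphi_p$ now follows from \eqref{xiC}.

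We claim that $p(C^*)=p(C)^*$. Let $I\in C$, and let $M$ be the union of the sets $K^*\in p(C)^*$, where $K$ runs through the components of $p(I)$. These sets $K^*$ are the components of $M$, and $|M|=|p(I)|$. The homomorphism $W\to W'$ induced by $\varphi_p$ sends $w_C$ to $w_{p(C)}$. It therefore maps $W_{I^*}$ into $w_{p(C)}^{-1}W'_{p(I)}w_{p(C)}=W'_M$. Hence $p(I^*)\subset M$, and $|p(I^*)|\leq|p(I)|$. Since $w_{C^*}=w_C^{-1}$, the same argument applied to $C^*$ gives the opposite inequality. So $p(I^*)=M$, which proves the claim.

It remains to show that if $J$ crosses $I$, then each component $K$ of $p(J)$ crosses a component of $p(I)$. Some $s\in J$ belongs to $I$ or is joined to an element of $I$. An element of $K\cap p(s)$ then belongs to $p(I)$ or, by {\bf(F2)}, is joined to an element of $p(I)$. So $K\cup K'$ is connected for some component $K'$ of $p(I)$. Neither of $K,K'$ contains the other, because neither of $I,J$ contains the other.
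\end{proof}

\section{Injectivity of $\xi$}

\subsection{The action on the free $\Q$-group}
Let $W=\mathfrak S_n$ with $n\geq2$, and let $\sigma_1,\dots,\sigma_{n-1}$ be the generators of $\mathcal B_n$. We identify the element $\{\sigma_p,\dots,\sigma_{q-1}\}$ of $\I$ with the interval of strands $[p,q]\subset[1,n]$, where $p<q$. Two sets \emph{overlap} if they meet and neither contains the other. Thus two elements of $\I$ cross exactly when the intervals overlap. In a nested set $C$ we have $I^*=w_C^{-1}(I)$.

For any interval $I=[p,q]\subset[1,n+1]$, put $x_I=x_p\cdots x_q$. If $C$ is a nested set, the family $(x_I)_{I\in C}$ is malnormal in $F$, since the images of its members in $\Z^{n+1}$ are primitive and pairwise non-proportional.

The group $\mathcal B_n$ acts on $F$ on the left: $\sigma_i$ sends $x_i$ to $x_ix_{i+1}x_i^{-1}$, sends $x_{i+1}$ to $x_i$, and fixes the other letters. If $\bar\beta$ denotes the permutation of a braid $\beta$, then $\beta(x_i)$ is conjugate to $x_{\bar\beta(i)}$. The full twist $\Delta_I^2$ sends $x_i$ to $x_Ix_ix_I^{-1}$ for $i\in I$ and fixes the other letters. By Corollary \ref{magnus}, we may regard $F^\Q$ as a subgroup of $\widehat F$.

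\begin{Lem}\label{action}
This action extends to an action of $\widehat{\mathcal B}_n$ on $\widehat F$. For $I\in\I$ and $r\in\Q$, the element $(\Delta_I^2)^r$ acts by an automorphism $\tau_I^r$ with
$$\tau_I^r(x_i)=x_I^{r}\,x_i\,x_I^{-r}\quad(i\in I),\qquad \tau_I^r(x_i)=x_i\quad(i\notin I).$$
The braids and the $\tau_I^r$ restrict to automorphisms of $F^\Q$.
\end{Lem}

\begin{proof}
Let $U_c$ be the group of automorphisms of $(F/\Gamma_cF)\otimes\Q$ that act trivially on the abelianization. By the Malcev correspondence, it is the group of rational points of a unipotent algebraic group, hence a nilpotent $\Q$-group. The pure braid group $P$ maps to $U_c$, and this map extends canonically to $\widehat P$. By uniqueness, the extensions are compatible with each other and with conjugation by $\mathcal B_n$. This defines the action.

The displayed formula defines an element of $U_c$ that fixes $x_I$, hence fixes all rational powers of $x_I$. As $r$ varies we therefore obtain a homomorphism $\Q\to U_c$, which sends $1$ to the action of $\Delta_I^2$. Since roots are unique in $U_c$, it sends $r$ to the action of $(\Delta_I^2)^r$. Finally, the automorphisms in the last statement and their inverses send each $x_i$ into $F^\Q$ and commute with root extraction. So they preserve $F^\Q$.
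\end{proof}

\begin{Def}
Let $C$ be a non-empty nested set. A \emph{fractional twist along $C$} is a product $\tau=\prod_{I\in C}\tau_I^{r_I}$ with $r_I\in\Q\setminus\Z$ for all $I$.
\end{Def}

The factors commute, because the elements $\Delta_I^2$, $I\in C$, do.

\subsection{Fractional twists and trees}
Fix a non-empty nested set $C$ and a fractional twist $\tau$ along $C$. We attach two trees to $C$.

The first is obtained by cutting the punctured disc along the round curves of $C$. Let $C^+=C\cup\{[1,n+1]\}$. The \emph{children} of $I\in C^+$ are the maximal sets among the singletons and the members of $C$ that are properly contained in $I$. They partition $I$. Each $I\in C$ is a child of a unique $I^+\in C^+$. Let $H_I$ be the subgroup of $F$ freely generated by the $x_K$, where $K$ runs through the children of $I$.

The group $F$ is the tree product of the $H_I$, where $H_I$ and $H_{I^+}$ are amalgamated along $\langle x_I\rangle$. Indeed, this tree product has a generator $x_K$ for each singleton and each member of $C$. Its relations express each $x_I$, $I\in C$, as the product over its children, and they serve to eliminate these generators. Let $X_C$ be the Bass-Serre tree. Its vertices are the cosets $gH_I$, and the edge $g\langle x_I\rangle$ joins $gH_I$ to $gH_{I^+}$.

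\begin{Lem}\label{hyp}
Suppose that the image of $y\in F$ in $\Z^{n+1}$ is the indicator vector of a set $Z$ which overlaps a member of $C$. Then $y$ is hyperbolic on $X_C$.
\end{Lem}

\begin{proof}
Otherwise $y$ is conjugate into some $H_I$, so $Z$ is a union of children of $I$. A member of $C$ contains $I$, or is disjoint from $I$, or lies in a child of $I$. In none of these cases does it overlap $Z$.
\end{proof}

For the second tree, let $L$ be the subgroup of $G_1$ generated by $F$ and the groups $x_I^\Q$, $I\in C$. By Theorem \ref{tower}, it is the tree product of these groups, amalgamated along the $\langle x_I\rangle$. Let $Y_C$ be its Bass-Serre tree. It has a vertex $v$ with stabilizer $F$. For each $I\in C$ it has an edge $e_I$ with stabilizer $\langle x_I\rangle$, which joins $v$ to a vertex $u_I$ with stabilizer $x_I^\Q$. The edges $e_I$ form a set of representatives of the $L$-orbits of edges.

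\begin{Lem}\label{twist}
We have $\tau(L)=L$. If $y\in F$ is hyperbolic on $X_C$, then $\tau(y)$ is hyperbolic on $Y_C$.
\end{Lem}

\begin{proof}
Let $I\in C$, and let $K$ be a singleton or a member of $C$. Then $\tau_I^r(x_K)=x_I^rx_Kx_I^{-r}$ if $K\subset I$, and $\tau_I^r(x_K)=x_K$ otherwise. The same formulas hold for the rational powers of $x_K$. So $\tau_I^r(L)\subset L$ for all $r$, and $\tau(L)=L$.

For $I\in C$, let $I_1\supsetneq\dots\supsetneq I_m=I$ be the members of $C$ containing $I$, and put
$$\eta_I=x_{I_1}^{r_{I_1}}\cdots x_{I_m}^{r_{I_m}} .$$
Put also $\eta_{[1,n+1]}=1$. Then $\eta_I=\eta_{I^+}x_I^{r_I}$ for $I\in C$. We claim that
\begin{equation}\label{conj}
\tau(h)=\eta_I\,h\,\eta_I^{-1}\qquad\text{for } I\in C^+,\ h\in H_I .
\end{equation}
Indeed, the factors of $\tau$ indexed by members not containing $I$ fix $H_I$ pointwise. Apply these first, and then the factors indexed by $I_m,\dots,I_1$, in this order. The factor indexed by $I_a$ acts as conjugation by $x_{I_a}^{r_{I_a}}$ on the smallest $\Q$-subgroup containing the $x_i$, $i\in I_a$. That subgroup contains the element obtained so far. This proves \eqref{conj}.

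By \eqref{conj}, the formula $f(gH_I)=\tau(g)\eta_Iv$ defines a $\tau$-equivariant map from the vertices of $X_C$ to those of $Y_C$. We extend it equivariantly by sending the edge $\langle x_I\rangle$ to the path with vertices
$$\eta_{I^+}v,\qquad \eta_{I^+}u_I=\eta_Iu_I,\qquad \eta_Iv .$$
This path is reduced, because $r_I\notin\Z$ implies $x_I^{r_I}v\neq v$.

The edges of $X_C$ at the vertex $H_I$ are the cosets $h\langle x_K\rangle$, where $h\in H_I$ and where $K\in C$ is $I$ or a child of $I$. The image of such an edge leaves $\eta_Iv$ along $\tau(h)\eta_Ie_K=\eta_Ihe_K$. So distinct edges at $H_I$ have images with distinct first edges. Thus $f$ sends reduced paths to reduced paths, and it doubles distances. If $y$ has unbounded orbits in $X_C$, then $\tau(y)$ has unbounded orbits in $Y_C$.
\end{proof}

The next proposition is the step from one cube to the next.

\begin{Prop}\label{step}
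Let $\psi$ be an automorphism of $F^\Q$ such that $\psi(F)\subset G_j$ and $(\psi(x_I))_{I\in C}$ is malnormal in $G_j$.

{\rm(i)} We have $\psi\tau(F)\subset G_{j+1}$.

{\rm(ii)} If $y\in F$ is hyperbolic on $X_C$, then $\psi\tau(y)$ is hyperbolic on $T_j$. In particular $\psi\tau(y)\notin G_j$.

{\rm(iii)} If $(y_a)$ is malnormal in $F$ and each $y_a$ is hyperbolic on $X_C$, then $(\psi\tau(y_a))$ is malnormal in $G_{j+1}$.
\end{Prop}

\begin{proof}
(i) The group $\psi\tau(L)=\psi(L)$ is generated by rational powers of elements of $G_j$.

(ii) Let $\varepsilon_I$ be the edge of $T_j$ attached to $\psi(x_I)$ by Corollary \ref{edges}. The automorphism $\psi$ maps the stabilizers of $v$, $e_I$ and $u_I$ into those of $v_j$, $\varepsilon_I$ and the other end of $\varepsilon_I$. So there is a $\psi$-equivariant simplicial map $\Psi:Y_C\to T_j$ with $\Psi(v)=v_j$ and $\Psi(e_I)=\varepsilon_I$. The edges $\varepsilon_I$ lie in distinct orbits, and the stabilizer of $\varepsilon_I$ is exactly $\psi(\langle x_I\rangle)$. Hence $\Psi$ is injective on edges, and so it is an isomorphism onto a subtree. By Lemma \ref{twist}, $\psi\tau(y)$ is hyperbolic, and its axis lies in $\Psi(Y_C)$.

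(iii) Suppose that $g\,\psi\tau(y_a)^m g^{-1}=\psi\tau(y_b)^{m'}$ with $g\in G_{j+1}$ and $m,m'\neq0$. Then $g$ maps the axis of $\psi\tau(y_a)$ to the axis of $\psi\tau(y_b)$. Both lie in $\Psi(Y_C)$, so $g\psi(h)\varepsilon_I=\psi(h')\varepsilon_{I'}$ for some $h,h'\in L$ and $I,I'\in C$. This forces $I=I'$ and $\psi(h')^{-1}g\psi(h)\in\psi(\langle x_I\rangle)$. Therefore $g\in\psi(L)=\psi\tau(L)$. Write $g=\psi\tau(l)$ with $l\in L$. Then
$$l\,y_a^m\,l^{-1}=y_b^{m'} .$$

The element $y_a^m$ fixes the vertex $v$ of $Y_C$. It fixes no edge at $v$: otherwise it would be conjugate in $F$ to a power of some $x_I$, $I\in C$, and would fix a vertex of $X_C$. So $v$ is its only fixed vertex. The same holds for $y_b^{m'}$. Hence $lv=v$, that is, $l\in F$. Malnormality in $F$ gives $a=b$ and $l\in\langle y_a\rangle$. Thus $g\in\langle\psi\tau(y_a)\rangle$.
\end{proof}

\begin{Thm}\label{general}
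Let $k\geq1$. For $1\leq j\leq k$, let $\tau_j$ be a fractional twist along a non-empty nested set $C_j$, and let $\beta_0,\dots,\beta_k\in\mathcal B_n$. Suppose that, for $1\leq j<k$ and every $J\in C_{j+1}$, the set $\bar\beta_j(J)$ overlaps a member of $C_j$. Then the image of $F$ under $\beta_0\tau_1\beta_1\cdots\tau_k\beta_k$ is contained in $G_k$ and is not contained in $G_{k-1}$.
\end{Thm}

\begin{proof}
Put $\psi_j=\beta_0\tau_1\beta_1\cdots\tau_j\beta_j$. We show by induction, for $0\leq j<k$, that $\psi_j(F)\subset G_j$ and that $(\psi_j(x_J))_{J\in C_{j+1}}$ is malnormal in $G_j$. For $j=0$ this holds because $\beta_0$ is an automorphism of $F$.

Let $1\leq j<k$. The elements $y_J=\beta_j(x_J)$, $J\in C_{j+1}$, form a malnormal family in $F$. The image of $y_J$ in $\Z^{n+1}$ is the indicator vector of $\bar\beta_j(J)$, so $y_J$ is hyperbolic on $X_{C_j}$ by Lemma \ref{hyp}. Parts (i) and (iii) of Proposition \ref{step}, applied to $\psi_{j-1}$ and $\tau_j$, complete the induction.

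We now apply Proposition \ref{step} to $\psi_{k-1}$ and $\tau_k$. By (i), the group $\psi_k(F)=\psi_{k-1}\tau_k(F)$ lies in $G_k$. Choose $[p,q]\in C_k$. Since $q\leq n$, the element $y=x_qx_{q+1}$ is defined, and $\{q,q+1\}$ overlaps $[p,q]$. By Lemma \ref{hyp} and (ii), $\psi_{k-1}\tau_k(y)\notin G_{k-1}$.
\end{proof}

\subsection{Injectivity of $\xi$}

\begin{proof}[Proof of Theorem \ref{depth}]
Let $(C_1,\dots,C_k)$ be a normal cube path representing $g$. By \eqref{xiC} and Lemma \ref{action}, $\xi(g)$ acts on $F^\Q$ as $\tau_1\Delta_{C_1}\cdots\tau_k\Delta_{C_k}$, where $\tau_j$ is the fractional twist along $C_j$ with all exponents equal to $-1/2$. Each $J\in C_{j+1}$ overlaps $I^*=w_{C_j}^{-1}(I)$ for some $I\in C_j$. So $w_{C_j}(J)$ overlaps $I$. Since $w_{C_j}$ is the permutation of $\Delta_{C_j}$, Theorem \ref{general} applies.
\end{proof}

\begin{Prop}\label{affine}
For $n\geq3$, the Coxeter group of type $\widetilde A_{n-1}$ has property {\bf(N)}.
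\end{Prop}

\begin{proof}
Put $N=2n$, and let $s_i$, $i\in\Z/N$, be the generators in type $\widetilde A_{N-1}$. Apply Proposition \ref{fold} to the folding $\widetilde A_{n-1}\to\widetilde A_{N-1}$. It then suffices to prove that $\xi(\gamma_{C_1}\cdots\gamma_{C_k})\neq1$ for a normal cube path of type $\widetilde A_{N-1}$, with $k\geq1$, in which the members of each $C_j$ have at most $n-1$ elements. The members of $C_j^*$ satisfy the same bound. We identify such a set $\{s_p,\dots,s_{q-1}\}$ with the arc $\{p,\dots,q\}$, which is a proper subset of $\Z/N$. Sets that cross give arcs that overlap.

Let $\delta=\sigma_1\cdots\sigma_{N-1}\in\mathcal B_N$. Then $\delta^N$ is central, $\delta\sigma_i\delta^{-1}=\sigma_{i+1}$ for $i\leq N-2$, and $\bar\delta(i)=i+1$ modulo $N$. Put $\theta(s_i)=\delta^{i-1}\sigma_1\delta^{1-i}$, so that $\theta(s_i)=\sigma_i$ for $1\leq i<N$. Any two generators can be rotated so as to avoid $s_0$. Hence $\theta$ is a homomorphism from the Artin-Tits group of type $\widetilde A_{N-1}$ to $\mathcal B_N$. It turns rotation into conjugation by $\delta$. It sends each $s_i^2$ to a pure braid, so $\widehat\theta$ is defined.

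The maximal members of $C_j$ are pairwise orthogonal proper subsets of a connected graph, so some generator belongs to no member of $C_j$. We can therefore write $C_j=D_j+a_j$, where $a_j$ is an integer and $D_j$ is a nested set for $\mathfrak S_N$. Then $C_j^*=D_j^*+a_j$, and
$$\widehat\theta(\xi(\gamma_{C_j}))=\delta^{a_j}\,\xi(\gamma_{D_j})\,\delta^{-a_j}.$$
By \eqref{xiC}, the product of these elements acts as $\beta_0\tau_1\beta_1\cdots\tau_k\beta_k$. Here $\tau_j$ is a fractional twist along $D_j$, $\beta_0=\delta^{a_1}$ and $\beta_j=\Delta_{D_j}\delta^{a_{j+1}-a_j}$, with $a_{k+1}=0$.

Let $j<k$ and $J\in D_{j+1}$. By normality, $J+a_{j+1}$ overlaps $I^*+a_j$ for some $I\in D_j$. So $\bar\beta_j(J)=w_{D_j}(J+a_{j+1}-a_j)$ overlaps $I$. By Theorem \ref{general}, applied to $\mathcal B_N$, the product acts non-trivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $F\subset G_{k-1}$ for all $k\geq1$, Theorem \ref{depth} shows that symmetric groups have property {\bf(N)}. So do the groups of type $\widetilde A_n$, $n\geq2$, by Proposition \ref{affine}. Proposition \ref{fold} transfers the property to types $B_n$, $I_2(m)$ and $\widetilde C_n$. We conclude by Proposition \ref{exist}.
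\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The map $\xi$ commutes with the projections to $W$. It thus embeds the pure cactus group in $\widehat P$, which is an inverse limit of torsion-free nilpotent groups.

(ii) Let $\mathcal U$ be the graded complex algebra generated by elements $t_{ij}$ subject to the infinitesimal braid relations. The monodromy of the formal Knizhnik-Zamolodchikov connection embeds $\widehat P$ in the group of units of the completion of $\mathcal U$ \cite{Koh}. So $\xi(g)$ has image $1+u+\cdots$, where $u\neq0$ is homogeneous of some degree $d\geq1$ and the remaining terms have higher degree.

Let $t_{ij}$ act on tensor products of $\mathfrak{gl}_N$-modules by the Casimir tensor in positions $i$ and $j$. By \cite{BN}, every non-zero element of $\mathcal U$ acts non-trivially on some $V_1\otimes\dots\otimes V_n$, where the $V_i$ are tensor powers of the defining representation of some $\mathfrak{gl}_N$. Choose these modules for $u$. In the corresponding monodromy representation, $\xi(g)-1$ has a non-zero term of order $\hbar^d$. By the Drinfeld-Kohno theorem \cite{Dri}, this representation is equivalent to the one given by the $R$-matrix of $U_\hbar(\mathfrak{gl}_N)$.
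\end{proof}

Our argument relies on a free group on which $P$ acts trivially in homology, and it does not cover the other spherical types.

\begin{Que}
Do the Coxeter groups of types $D_n$, $E_6$, $E_7$ and $E_8$ have property {\bf(N)}? Types $H_3$, $F_4$ and $H_4$ fold into $D_6$, $E_6$ and $E_8$. So, by Proposition \ref{fold}, a positive answer would settle all irreducible spherical types.
\end{Que}

\end{document}
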